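\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbf E}
\newcommand{\bP}{\mathbf P}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Sharp nonuniqueness for the martingale problem]{Nonuniqueness for the Planar Martingale Problem and the Sharp Regularity of the Diffusion Coefficient in It\^o and Young SDEs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the martingale problem for a bounded, uniformly elliptic, time-dependent diffusion coefficient can have several solutions in dimension two. The coefficient is diagonal, and smooth outside a compact set of arbitrarily small dimension. As a consequence, in every dimension $d\ge2$ the condition $\sigma\in L^q_t\dot W^{s,p}_x$, with $s\le1$ and $q<\infty$, guarantees uniqueness in law for elliptic It\^o and Young SDEs if and only if $d/p+2/q\le s$. For time-independent coefficients in dimension $d\ge3$ the exact condition is $sp\ge d$. Krylov--Young estimates do not restore uniqueness.
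\end{abstract}
\maketitle

\section{Introduction}
A diffusion is usually specified by its local covariance $a=\sigma\sigma^\top$, and the martingale problem of Stroock and Varadhan asks whether this determines its law. Suppose that $a$ is bounded, measurable and uniformly elliptic. A solution then exists \cite{K80}, and it is unique if $a$ is continuous in space, uniformly in time \cite{SV}. No continuity is needed if $d=1$, or if $d=2$ and $a$ does not depend on time; see \cite{K69} and \cite[Exercises 7.3.3 and 7.3.4]{SV}. For $d\ge3$, Nadirashvili \cite{Na} showed that uniqueness can fail. To our knowledge the remaining case, that of time-dependent coefficients in the plane, has been undecided. So has the question of how much Sobolev regularity uniqueness requires.

The same questions arise for the hybrid equation
\begin{equation}\label{eq:SDE}
dX_t=b(t,X_t)\,dt+g(X_t)\,d\gamma_t+\sigma(t,X_t)\,dW_t ,
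\end{equation}
where $W$ is a Brownian motion in $\R^d$ and $\gamma$ is a deterministic $\beta$-H\"older path with $\beta>\frac12$. Bugini, Coghi, L\^e and Ling \cite{BCLL} recently proved that its martingale problem has exactly one solution obeying what they call Krylov--Young estimates. They allow quite irregular $b$ and $g$, but $\sigma$ must be uniformly continuous, and H\"older in space uniformly in time.

Here we determine how far such hypotheses on $\sigma$ can be relaxed. \emph{Uniqueness fails in the plane, and in every dimension $d\ge2$ it fails in each Sobolev class that is supercritical for parabolic scaling.}

\subsection{Notation}
Throughout, $s\in(0,1]$ and $p,q\in[1,\infty]$. We write $[f]_{s,p}$ for the seminorm of $W^{s,p}(\R^d)$. This is $\|\nabla f\|_{L^p}$ if $s=1$, the $s$-H\"older seminorm if $p=\infty$, and otherwise
\[
[f]_{s,p}^p=\iint\frac{|f(x)-f(y)|^p}{|x-y|^{d+sp}}\,dx\,dy .
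\]
A Borel matrix field $\sigma$, and likewise $a=\sigma\sigma^\top$, is called \emph{elliptic} if $C^{-1}I\le a\le CI$ for some constant $C$. The class $\mathcal E^q_{s,p}$ consists of the elliptic $\sigma$ on $[0,1]\times\R^d$ for which $t\mapsto[\sigma(t,\cdot)]_{s,p}$ belongs to $L^q$.

A law on continuous paths solves the \emph{martingale problem} for $a$, started from $x$, if $X_0=x$ and
\[
f(X_t)-\frac12\int_0^t(a:D^2f)(u,X_u)\,du
\]
is a martingale for every $f\in C_c^\infty(\R^d)$. When $a$ is smooth and elliptic, we call the unique solution the \emph{$a$-diffusion}. For time-independent $a$ the time horizon is infinite. A weak solution of \eqref{eq:SDE} is required to have $\vartheta$-H\"older paths for all $\vartheta<\frac12$, and $\int g(X)\,d\gamma$ is a pathwise Young integral.

\subsection{Main results}
The first result is the construction of counterexamples.

\begin{theorem}\label{thm:non}
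Let $\delta\in(0,\frac16]$.
\begin{enumerate}[(a)]
\item Let $d\ge2$. There is a diagonal elliptic $\sigma$ on $[0,1]\times\R^d$, equal to $I$ outside a compact set and smooth outside a compact set of Hausdorff dimension at most $\delta$, such that
\[
\sigma\in\mathcal E^q_{s,p}\qquad\text{whenever}\quad \frac dp+\frac2q>s+\delta
\]
and the following holds. There are disjoint closed sets $Z_0,Z_1\subset\R^d$ such that, from every $x$ near the origin, the martingale problem has two solutions $\bP^0,\bP^1$ with $\bP^\iota(X_1\in Z_\iota)\ge1-\delta$ for $\iota=0,1$.
\item Let $d\ge3$. There is a time-independent elliptic $\sigma$, equal to $I$ outside a compact set and smooth outside a compact set of Hausdorff dimension at most $\delta$, such that $[\sigma]_{s,p}<\infty$ whenever $d/p>s+\delta$, and the martingale problem has two different solutions from some starting point.
\end{enumerate}
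\end{theorem}

For the full equation \eqref{eq:SDE} we use the following hypothesis, which includes the It\^o case $g=0$.

\begin{assumption}\label{ass}
The drift $b$ is bounded and Borel, $g\in C_c^\infty(\R^d;\R^d)$, and $\gamma\in C^\beta([0,1])$ for some $\beta>\frac12$.
\end{assumption}

\begin{theorem}\label{thm:sharp}\leavevmode
\begin{enumerate}[(a)]
\item Let $d\ge2$ and $q<\infty$, and fix any $b,g,\gamma$ as in Assumption \ref{ass}. Equation \eqref{eq:SDE} has a weak solution, unique in law, for every $\sigma\in\mathcal E^q_{s,p}$ and every starting point if and only if
\[
\frac dp+\frac2q\le s .
\]
The same holds for $q=\infty$ provided $sp\ne d$.
\item Let $d\ge3$. The martingale problem is well posed for every time-independent elliptic $\sigma$ with $[\sigma]_{s,p}<\infty$ if and only if $sp\ge d$.
\end{enumerate}
\end{theorem}

The new part of Theorem \ref{thm:sharp} is necessity. Sufficiency follows from Krylov's theory of VMO coefficients \cite{K07}. We do not decide the endpoint $q=\infty$, $sp=d$ in (a).

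Taking $p=\infty$, the condition $\sigma\in L^q_tC^s_x$ gives uniqueness exactly when $sq\ge2$. In particular, the exponent $2$ in the classical condition $\sigma\in L^2_t\mathrm{Lip}_x$ cannot be lowered, even for elliptic $\sigma$ and for uniqueness in law. Proposition \ref{prop:KY} shows that, for small $\delta$, both solutions in Theorem \ref{thm:non}(a) satisfy the Krylov--Young estimates. Hence the continuity hypotheses on $\sigma$ in \cite[Theorem 1.3]{BCLL} cannot be replaced by $\sigma\in L^q_tC^s_x$ with $sq<2$, already for $b=g=0$.

\subsection{Idea of the analysis and organization}
We build smooth coefficients $a_n^0$ and $a_n^1$ that differ only on finitely many boxes of size $\eps^n$. The diffusion reads the bit $\iota\in\{0,1\}$ in these boxes and displays it at scale one.

Ellipticity forces a fixed positive probability of error each time the bit passes to the next scale. If it were simply copied, it would be lost as $n\to\infty$. We therefore let each scale consult the next smaller one three times and take a majority. The error probabilities then satisfy
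\begin{equation}\label{eq:rec}
\pi_0\le\delta,\qquad \pi_{n+1}\le3\pi_n^2+\delta/2 ,
\end{equation}
which gives $\pi_n\le\delta$ for all $n$ when $\delta\le\frac16$.

\emph{Time-dependent coefficients.} One coordinate can be nearly frozen while another diffuses until it reaches a prescribed function of the first, modulo one. Two coordinates thus serve as two registers, which is enough to count three votes.

\emph{Time-independent coefficients.} The particle slides along straight tracks, each of which ends on the side of the next. The votes are recorded by the branch it takes. Three dimensions are needed to keep the tracks from crossing.

In both constructions the number of smaller copies is fixed \emph{before} the scale ratio $\eps$ is chosen. This is why the singular set can have arbitrarily small dimension, and why the regularity is sharp.

Section \ref{sec:sub} contains the part common to both constructions. Sections \ref{sec:time} and \ref{sec:aut} prove the two halves of Theorem \ref{thm:non}. Section \ref{sec:young} treats Theorem \ref{thm:sharp} and the Krylov--Young estimates.

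\subsection{Literature discussion}
The closest earlier works are the counterexample of Nadirashvili \cite{Na} and its reworking by Safonov \cite{S99}. Both concern measurable time-independent coefficients in dimension $d\ge3$. We share their strategy of producing two smooth approximations of one coefficient by an iteration over scales.

On the positive side, uniqueness is known for piecewise constant coefficients on polyhedra \cite{BP}, for certain countable sets of discontinuities \cite{CEF}, and for coefficients that are VMO in space \cite{K07}. In the time-independent case Safonov \cite{S94} proved uniqueness when the set of discontinuities is closed and its Hausdorff dimension is small in terms of the ellipticity constant. Theorem \ref{thm:non}(b) shows that this dependence on the ellipticity constant cannot be removed.

Sobolev conditions on $\sigma$ at or above the scaling threshold are standard in the theory of strong solutions \cite{Zh,K21}. Hess-Childs and Rowan \cite{HR} recently proved a sharp result on pathwise nonuniqueness for irregular drifts; in their examples the law remains unique. For rough SDEs and their martingale problem we refer to \cite{FHL,Hu,BCLL}.

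Three ideas are borrowed from other subjects. Error correction by iterated majority is due to von Neumann \cite{vN}. Carrying information up from infinitely small scales by a self-similar field is the mechanism of Depauw's example \cite{De} for transport equations. Martingales on segments that end in the interiors of other segments appear in the T-graphs of Kenyon and Sheffield \cite{KS}.

\section{Self-similar coefficients}\label{sec:sub}
Fix $\eps\in(0,1)$. In the time-dependent case we work on $\R\times\R^d$ with maps $S_k(t,x)=(t_k+\eps^2t,z_k+\eps x)$. In the time-independent case we work on $\R^d$ with maps $S_k(x)=z_k\pm\eps x$.

\begin{definition}
A \emph{substitution} consists of a bounded set $U$, maps $S_1,\dots,S_N$ as above, and three smooth symmetric matrix fields $A,a_0^0,a_0^1$ such that:
\begin{enumerate}[(i)]
\item the three fields equal $I$ outside $U$, and lie between $\kappa I$ and $I$ for some $\kappa>0$;
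\item the sets $S_kU$ are pairwise disjoint subsets of $U$, and $A=I$ on each of them.
\end{enumerate}
\end{definition}

For a finite word $\omega=k_1\dots k_n$, possibly empty, put $S_\omega=S_{k_1}\circ\dots\circ S_{k_n}$. Given a substitution, define
\begin{equation}\label{eq:an}
a^\iota_{n+1}=A+\sum_{k=1}^N(a_n^\iota-I)\circ S_k^{-1},\qquad
a=I+\sum_\omega(A-I)\circ S_\omega^{-1}.
\end{equation}
Thus $a_{n+1}^\iota$ is smooth, equals $a_n^\iota\circ S_k^{-1}$ on $S_kU$, and equals $A$ elsewhere. By (ii), at each point at most one term of the last sum is nonzero. All these fields therefore lie between $\kappa I$ and $I$.

We shall use two standard facts without comment. Diffusions whose smooth coefficients agree on an open set have the same law until they leave it. By Brownian scaling, the image under $S_k$ of the $a_n^\iota$-diffusion is the $(a_n^\iota\circ S_k^{-1})$-diffusion.

\begin{lemma}\label{lem:sub}
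Suppose that $N\eps^\delta\le1$ with $\delta\in(0,1)$, and let $\sigma=a^{1/2}$.
\begin{enumerate}[(i)]
\item The field $\sigma$ is smooth outside a compact set $K$ of Hausdorff dimension at most $\delta$.
\item In the time-dependent case, $t\mapsto[\sigma(t,\cdot)]_{s,p}$ is in $L^q$ if $d/p+2/q>s+\delta$. In the time-independent case, $[\sigma]_{s,p}<\infty$ if $d/p>s+\delta$.
\item The laws of the $a_n^\iota$-diffusions started from $x$ are tight, and every limit point solves the martingale problem for $a$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The compact sets $K_n=\bigcup_{|\omega|=n}S_\omega\overline U$ decrease, and $K_n$ is a union of $N^n$ sets of diameter at most $C\eps^n$. Hence $K=\bigcap_nK_n$ has dimension at most $\delta$. Outside $K_m$ we have $a=a_n^\iota$ for all $n\ge m$, so $a$ is smooth outside $K$.

(ii) By disjointness, $\sigma-I=\sum_\omega(A^{1/2}-I)\circ S_\omega^{-1}$, and $A^{1/2}-I\in C_c^\infty$. By scaling and the triangle inequality, the norm in question is at most
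\[
C\sum_{n\ge0}N^n\eps^{n(d/p+2/q-s)}<\infty .
\]
In the time-independent case the term $2/q$ is absent.

(iii) Tightness follows from $a_n^\iota\le I$. Krylov's estimate \cite[Chapter 2]{K80} gives
\[
\E\int_0^T\mathbf 1_B(t,X_t)\,dt\le C(d,\kappa,T)\,|B|^{1/(d+1)}
\]
for all these diffusions and all Borel sets $B\subset\R^{1+d}$. For open $B$ it passes to limit points by lower semicontinuity. Since $|K_m|\to0$, the expected time spent in $K_m$ up to time $T$ tends to zero, uniformly over the diffusions and their limit points.

Let $f\in C_c^\infty$ and $n\ge m$. The functional $f(X_t)-\frac12\int_0^ta_m^\iota:D^2f\,du$ is bounded and continuous on path space. Under the $a_n^\iota$-diffusion it differs from a martingale by at most $C$ times the time spent in $K_m$. It differs by at most the same amount from the functional with $a$ in place of $a_m^\iota$. Letting $n\to\infty$ along the subsequence and then $m\to\infty$ proves the claim.
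\end{proof}

\section{Time-dependent coefficients}\label{sec:time}
Throughout this section $d\ge2$.

\subsection{Gates}
Fix $\eta\in(0,1)$ and put $\tau=1/\eta$.

\begin{lemma}\label{lem:gate}
Let $i\ne j$, let $f\in C^\infty(\R)$ have bounded derivative, and let $\lambda,\rho\in(0,1]$. There is a smooth diagonal elliptic field $\hat a\le I$ on $[0,\tau]\times\R^d$, equal to $I$ for $t$ near $0$ and near $\tau$, with the following property. From every $x$, with probability at least $1-\eta$, the $\hat a$-diffusion satisfies
\begin{equation}\label{eq:gate}
\begin{gathered}
\dist\big(X^i_\tau,f(x_j)+\lambda\Z\big)\le\rho,\qquad |X_\tau^i-x_i|\le\lambda+\rho,\\
|X^k_\tau-x_k|\le\rho\quad\text{for } k\ne i .
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
Let $r=\eta\rho\lambda/8$. Take a smooth $\lambda$-periodic $\chi:\R\to[0,1]$ with $\chi(0)=0$ and with $\chi(y)=1$ when $\dist(y,\lambda\Z)\ge r$. The field $\sigma_0(y)=\chi(y_i-f(y_j))\,e_i\otimes e_i$ is Lipschitz. Let $dY=\sigma_0(Y)\,dW$ with $Y_0=x$.

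Only the $i$th coordinate moves, and $V=Y^i-f(x_j)$ solves $dV=\chi(V)\,dW^i$. By pathwise uniqueness, $V$ stays in an interval $[m\lambda,(m+1)\lambda]$. It is a Brownian motion until it comes within $r$ of an endpoint. This takes mean time at most $\frac14$, so it happens before time $\tau$ except with probability $\eta/4$. From then on, the distance to that endpoint is a nonnegative martingale starting at a value at most $r$. It ever exceeds $\rho/2$ with probability at most $2r/\rho\le\eta/4$. Hence $Y$ satisfies \eqref{eq:gate} with $\rho/2$ in place of $\rho$, except with probability $\eta/2$.

Now let $\psi:[0,\tau]\to(0,1]$ be smooth and equal to $1$ near both endpoints. Put $\hat\sigma=\sigma_0+\psi(t)(I-\sigma_0)$ and $\hat a=\hat\sigma^2$. If $dX=\hat\sigma(t,X)\,dW$ and $X_0=x$, Gronwall's lemma gives
\[
\E|X_\tau-Y_\tau|^2\le C\int_0^\tau\psi^2\,dt,
\]
with $C$ independent of $x$ and $\psi$. Choose $\psi$ so that the right side is at most $\eta\rho^2/8$. Then $|X_\tau-Y_\tau|\le\rho/2$ except with probability $\eta/2$.
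\end{proof}

We call this field the \emph{gate} $x_i\leftarrow f(x_j)\bmod\lambda$. Its ellipticity constant depends on $f$, $\lambda$ and $\rho$, but its duration does not.

\subsection{The substitution}
Put
\[
G=3d+7,\qquad \eta=\frac{\delta}{2G+8},\qquad\tau=\frac1\eta,\qquad\lambda=\frac1{100},
\]
and choose an integer $R\ge2$ with $2dG\tau\le\eta(R-1)^2$. Let $\Lambda=\lambda\Z^d\cap[-R,R]^d$ and $N=3\,\#\Lambda$. Then choose $\eps$ so that
\[
\lambda/\eps\in\mathbb N,\qquad\eps(R+1)<\lambda/2,\qquad N\eps^\delta\le1 .
\]
Set $T=G\tau/(1-3\eps^2)\le2G\tau$. All gates below have accuracy $\rho=\eps/d$. By Doob's inequality, every diffusion with coefficient at most $I$ that starts in $[-1,1]^d$ satisfies
\begin{equation}\label{eq:stay}
\bP\big(X_t\in(-R,R)^d\text{ for all }t\le T\big)\ge1-\eta .
\end{equation}

The output sets are
\[
Z_\iota=\{x:\dist(x_1,\tfrac\iota2+\Z)\le\tfrac1{10}\},\qquad\iota=0,1 .
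\]
Choose smooth $1$-periodic functions $\varphi,\mu:\R\to[0,1]$ such that $\varphi(x_1)=\iota$ on $Z_\iota$, and
\[
\mu=0\ \text{ on }[-0.07,0.27],\qquad\mu=\tfrac12\ \text{ on }[0.33,0.67].
\]
We fill $[0,T]$ with the following schedule. It begins with the gate $x_1\leftarrow0\bmod1$. Three rounds $k=1,2,3$ follow, each with four stages.
\begin{enumerate}[(1)]
\item \emph{Rounding.} Apply the gates $x_i\leftarrow0\bmod\lambda$ for $i=1,\dots,d$.
\item \emph{Call.} Use the coefficient $I$ on an interval $[t_k,t_k+\eps^2T]$.
\item \emph{Counting.} Apply the gate $x_2\leftarrow x_1+\frac15\varphi(x_1/\eps)\bmod1$.
\item \emph{Writing.} Apply $x_1\leftarrow x_2\bmod1$ if $k<3$, and $x_1\leftarrow\mu(x_2)\bmod1$ if $k=3$.
\end{enumerate}
There are $G$ gates, so the total duration is $G\tau+3\eps^2T=T$.

Let $\hat A$ be the resulting field, extended by $I$ to all times. Put $A=I+\Theta(x)(\hat A-I)$, where $\Theta\in C_c^\infty((-R-1,R+1)^d)$ takes values in $[0,1]$ and equals $1$ on $[-R,R]^d$. Define $a_0^\iota$, with the same cutoff, from the schedule that is $I$ until time $T-\tau$ and then applies $x_1\leftarrow\iota/2\bmod1$. Finally, let
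\[
U=(0,T)\times(-R-1,R+1)^d,\qquad S_{k,z}(t,x)=(t_k+\eps^2t,\ z+\eps x)
\]
for $k=1,2,3$ and $z\in\Lambda$. Because $\eps(R+1)<\lambda/2$, these data form a substitution with $N$ maps. All the fields are diagonal.

\subsection{Nonuniqueness}
Let $\pi_n$ be the supremum, over $\iota\in\{0,1\}$ and starting points in $[-1,1]^d$, of the probability that the $a_n^\iota$-diffusion has $X_T\notin Z_\iota$.

\begin{proposition}\label{prop:time}
The numbers $\pi_n$ satisfy \eqref{eq:rec}.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:gate} and \eqref{eq:stay}, $\pi_0\le2\eta\le\delta$. Consider now the $a_{n+1}^\iota$-diffusion. Say that call $k$ \emph{starts at} $z\in\Lambda$ if $X_{t_k}\in z+\eps[-1,1]^d$. We discard the following events.
\begin{itemize}
\item The path leaves $(-R,R)^d$. This has probability at most $\eta$, by \eqref{eq:stay}.
\item The path stays in that cube, but \eqref{eq:gate} fails for some gate. This has probability at most $G\eta$, by the Markov property.
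\item Some call starts at a point $z$, and the path leaves $z+\eps(-R,R)^d$ during that call. This has probability at most $3\eta$, by scaling and \eqref{eq:stay}.
\end{itemize}
Their total probability is at most $(G+4)\eta=\delta/2$.

Let $B_k$ be the event that call $k$ starts at some $z$, stays in $z+\eps(-R,R)^d$, and ends outside $z+\eps Z_\iota$. Inside this cube the rescaled process is the $a_n^\iota$-diffusion. Therefore $\bP(B_k\mid\mathcal F_{t_k})\le\pi_n$, and at least two of the $B_k$ occur with probability at most $3\pi_n^2$. We discard this event too, and show that $X_T\in Z_\iota$ on the remaining one.

After each rounding stage, every coordinate is within $d\rho=\eps$ of $\lambda\Z$. So each call starts at some $z\in\Lambda$. Define its vote by
\[
V_k=\varphi\big(X^1_{t_k+\eps^2T}/\eps\big)\in[0,1].
\]
Since $z/\eps\in\Z^d$, we have $V_k=\iota$ unless $B_k$ occurs. At least two votes thus equal $\iota$. Hence $\frac15(V_1+V_2+V_3)$ lies in $[0,0.2]$ if $\iota=0$, and in $[0.4,0.6]$ if $\iota=1$.

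We follow the count modulo one. After the first gate, $X^1$ is within $\rho$ of $0$. In each round, the rounding stage moves $X^1$ by at most $\lambda+\eps$, and the call moves it by at most $\lambda/2$. Counting adds $V_k/5$, and counting and writing together make an error of at most $2\rho\le\eps$. The error per round is at most $\frac32\lambda+2\eps\le2\lambda$.

Just before the last gate, therefore, $X^2$ is within $7\lambda=0.07$ of $\frac15(V_1+V_2+V_3)$ modulo one. It follows that $\mu(X^2)=\iota/2$, and the last gate gives $X_T\in Z_\iota$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:non}(a)]
For $x\in[-1,1]^d$, let $\bP^\iota$ be a limit point of the $a_n^\iota$-diffusions started from $x$. By Lemma \ref{lem:sub}, both laws solve the martingale problem for $a$, and $\sigma=a^{1/2}$ has the stated regularity. Since $Z_\iota$ is closed and $\pi_n\le\delta$, we have $\bP^\iota(X_T\in Z_\iota)\ge1-\delta$. A parabolic rescaling brings $T$ to $1$.
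\end{proof}

\section{Time-independent coefficients}\label{sec:aut}
Throughout this section $d\ge3$, and coordinate indices are read modulo $d$. Put $Q=(-1,1)^d$ and $v_*=d^{-1/2}(1,\dots,1)$. The bit will be displayed by the exit point from $Q$, with output sets
\[
F_\iota=\{x:|x_{\iota+1}|=1,\ |x_j|\le\tfrac12\text{ for }j\ne\iota+1\},\qquad\iota=0,1 .
\]

\subsection{Tracks}
A \emph{track} with direction $v$, where $|v|=1$, is a right cylinder $\mathcal T=z+C+[-\ell,\ell]v$ with $\ell\le1$. Its cross-section $C\subset v^\perp$ is compact and convex, with nonempty relative interior. Given $\kappa\in(0,\ell)$, we equip $\mathcal T$ with the coefficient
\begin{equation}\label{eq:track}
v\otimes v+\chi\,(I-v\otimes v).
\end{equation}
Here $\chi$ is smooth with values in $[\kappa,1]$, equals $1$ near $\partial\mathcal T$, and equals $\kappa$ at the points of $\mathcal T$ whose distance from $\partial\mathcal T$ is at least $\kappa$.

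A particle that touches a flat side of a track slides along it to one of the ends. The next lemma makes this precise.

\begin{lemma}\label{lem:track}
Let $x\in\mathcal T$, let $\mathbf n\perp v$ be a unit vector, and let $\kappa\le\rho\le1$. Consider the tubes
\[
\mathcal N_c=\{y:|(y-z)\cdot v|<\ell,\ \dist(y,x+\R v)<c\}.
\]
Let $\hat a\le I$ be smooth, elliptic, and given by \eqref{eq:track} on $\mathcal T$. Assume that for $y\in\mathcal N_{2\rho}$,
\begin{equation}\label{eq:tube}
y\in\mathcal T\ \text{ if }(y-x)\cdot\mathbf n\ge0,\qquad
\hat a(y)\mathbf n=\mathbf n\ \text{ if }(y-x)\cdot\mathbf n<0 .
\end{equation}
Then the $\hat a$-diffusion started from $x$ leaves $\mathcal N_\rho$ through one of its two ends with probability at least $1-6d\sqrt\kappa/\rho$.
\end{lemma}

\begin{proof}
Let $\tau$ be the exit time, $V=(X-z)\cdot v$ and $M=(X-x)\cdot\mathbf n$. Before time $\tau$, on $\{M>\kappa\}$, we have $d\langle M\rangle=\chi\,d\langle V\rangle$, with $\chi=\kappa$ unless $|V|>\ell-\kappa$. It\^o's formula for $(M-\kappa)_+^2$, $V^2$ and $(|V|-\ell+\kappa)_+^2$ gives
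\[
\E(M_\tau-\kappa)_+^2\le\kappa\,\E\langle V\rangle_\tau+\E\int_0^\tau\mathbf 1_{\{|V|>\ell-\kappa\}}\,d\langle V\rangle\le\kappa\ell^2+\kappa^2\le2\kappa .
\]
Hence $\E(M_\tau)_+\le3\sqrt\kappa$. Since $M_\tau$ has mean zero and is bounded by $\rho$,
\[
\E M_\tau^2\le\rho\,\E|M_\tau|=2\rho\,\E(M_\tau)_+\le6\rho\sqrt\kappa .
\]
Throughout the tube, $e\cdot\hat ae\le\mathbf n\cdot\hat a\mathbf n$ for every unit vector $e\perp v$. Thus $\E\dist(X_\tau,x+\R v)^2\le6d\rho\sqrt\kappa$, and Chebyshev's inequality concludes the proof.
\end{proof}

We also need to know that thin sets are avoided, whatever the coefficient does away from them.

\begin{lemma}\label{lem:polar}
Let $E$ be a finite union of compact convex sets of dimension at most $d-2$, and let $h,\eta>0$. There is $\zeta\in(0,h/8)$ with the following property. Let $\hat a$ be any smooth elliptic field that equals $I$ where $\dist(\cdot,E)<h$, and let $x\in Q$ satisfy $\dist(x,E)\ge h$. Then the $\hat a$-diffusion started from $x$ comes within $2\zeta$ of $E$ before leaving $Q$ with probability at most $\eta$.
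\end{lemma}

\begin{proof}
Each passage from distance $h$ to distance $h/2$ involves a displacement of at least $h/2$. By orthogonality of martingale increments, the expected number of such passages before leaving $Q$ is at most $4d/h^2$. After each one, the process is a Brownian motion until it is again at distance $h$.

The set $E$ has zero Newtonian capacity. So the probability that a Brownian motion started at distance $h/2$ ever comes within $2\zeta$ of $E$ tends to zero with $\zeta$, uniformly in the starting point. Choose $\zeta$ so that it is at most $\eta h^2/(4d)$.
\end{proof}

\subsection{The network}
We first draw a finite tree of segments and then thicken it.

\emph{Step 1: the tree.} Start with the diagonal $[0,\sqrt d]\,v_*$, which serves only as an obstacle, and a short \emph{root} segment centred at $0$ and orthogonal to $v_*$. To \emph{attach} a segment at a free endpoint $z$ of a parent segment means to add a segment with midpoint $z$ that is not parallel to the parent. We always take it so short that it lies in $\frac14Q$ and meets the existing figure only at $z$.

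Fix an orthonormal basis $v_1,\dots,v_d$ with $v_d=v_*$. A \emph{round} at a free endpoint is the following operation. Attach a segment orthogonal to both the parent and $v_1$. At its two endpoints attach segments with direction $v_1$, at their endpoints segments with direction $v_2$, and so on up to $v_d$. The last segments are called \emph{entries}, and their endpoints \emph{sites}. At each site attach $d$ segments, with directions $e_1,\dots,e_d$. These are the \emph{outlets}, and their endpoints are the new free endpoints.

Perform a round at every free endpoint, three times in succession. Each final free endpoint is reached from the root through exactly three outlets. Label it $0$ if at least two of them have direction $e_2$, and label it $1$ otherwise.

We now join these endpoints to $\partial Q$, one at a time. Let $z$ have label $\iota$, and put $e=e_{\iota+1}$. Choose a unit vector $u_1$ orthogonal to the parent and to $e$, and a unit vector $u_2$ orthogonal to $u_1$ and to $e$. Attach a segment with direction $u_1$ at $z$, and two equal segments with direction $u_2$ at its endpoints. Through the four points $z\pm\ell_1u_1\pm\ell_2u_2$ so obtained, draw the \emph{chords} of $Q$ with direction $e$. They end in $F_\iota$.

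The projection of the earlier figure along $e$ is a finite union of segments. So for almost every $(\ell_1,\ell_2)$ the chords miss the earlier figure, and we choose such lengths.

This completes the main tree. Let $N$ be its number of sites. We also draw two \emph{initial trees}, for $\iota=0,1$. They have the same root and no rounds, and both endpoints of the root are joined to $F_\iota$ in the way just described.

\emph{Step 2: parameters.} Put $\eta=\delta/18$. Choose $r>0$ much smaller than all lengths of segments in the three figures, and than all distances between disjoint segments of any one figure. Put $h=\eta r/(20d)$. Let $E$ be the union of $L=[r+h,\sqrt d]\,v_*$ and the $(d-2)$-dimensional faces of $\overline Q$. Take $\zeta$ from Lemma \ref{lem:polar}. Then choose, in this order,
\begin{gather*}
\eps\le r\ \text{ with }N\eps^\delta\le1,\qquad\theta=\frac{\eps\zeta}{12d},\qquad\rho=\frac\theta4,\\
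\kappa\le\rho\ \text{ with }(3d+10)\frac{6d\sqrt\kappa}{\rho}\le3\eta .
\end{gather*}
For a site $z$ put $S_z(\xi)=z\pm\eps\xi$, with the sign chosen so that $S_zL$ lies on the entry ending at $z$. We call $\xi$ the \emph{local coordinates} at $z$.

\emph{Step 3: thickening.} We replace the segments by tracks as follows.
\begin{enumerate}[(1)]
\item The cross-section of the root is a centred cube of side $2r$, with one axis along $v_*$. A flat side of this track contains the \emph{starting disc}
\[
\Gamma=\{x:x\cdot v_*=r,\ |x-rv_*|\le r/2\}.
\]
\item The outlet with direction $e_{i+1}$ at a site becomes two tracks, called \emph{walls of type $i$}. In local coordinates their cross-sections are
\begin{equation}\label{eq:wall}
\{1\le\pm\xi_i\le2,\quad|\xi_j|\le1-\zeta\text{ for }j\ne i,i+1\}.
\end{equation}
\item Any other segment has a direction $v'$ orthogonal to the direction $v$ of its parent. Let $C$ be the cross-section of the parent, or the convex hull of both cross-sections if the parent is an outlet. Let $\Pi$ be the orthogonal projection onto $\{v,v'\}^\perp$. The new cross-section is
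\begin{equation}\label{eq:cross}
C'=\{y+tv:\ y\perp v,v',\ \dist(y,\Pi C)\le\theta,\ |t|\le\theta\}.
\end{equation}
We shorten the parent by $\theta$ at this end, so that its end face lies in a flat side of the new track.
\item Each entry is cut off at distance $\eps(r+h)$ from its two sites. Chords end on $\partial Q$.
\end{enumerate}

All cross-sections have size $O(r)$, so tracks that come from disjoint segments are well separated. At a junction of type (3), the new track lies beyond the end hyperplane of its parent. It remains to examine the sites.

By \eqref{eq:cross}, $C'$ lies within $2\theta$ of the projection of $C$ along $v'$. The projections along $v_1,\dots,v_d$ have product zero. Hence an entry track lies within $2d\theta$ of its axis. In local coordinates, this track and its $2\rho$-neighbourhood lie within $\zeta/4$ of the line $\R v_*$, where the numbers $|\xi_j|$ differ from one another by at most $\zeta/2$. On a wall of type $i$ we have $|\xi_i|-|\xi_{i+2}|\ge\zeta$. So this neighbourhood misses the walls.

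Walls of different types $i$ and $k$ are disjoint as well. Indeed, a common point would have $|\xi_i|,|\xi_k|\ge1$. By \eqref{eq:wall} this forces $k=i+1$ and $i=k+1$, which is impossible for $d\ge3$.

The tracks thus have disjoint interiors. Define $A$ by \eqref{eq:track} on the tracks of the main tree, and $A=I$ elsewhere. Define $a_0^\iota$ in the same way from the initial trees. Put
\[
U=\{x\in Q:\dist(x,E)\ge h\}.
\]
This set contains $\Gamma$, the interiors of all tracks, and the pairwise disjoint cubes $S_zQ$. The only track that meets $S_zQ$ is the entry, and it misses $S_zU$. We have therefore defined a substitution.

\subsection{Nonuniqueness}
Let $\pi_n$ be the supremum, over $\iota\in\{0,1\}$ and starting points in $\Gamma$, of the probability that the $a_n^\iota$-diffusion leaves $Q$ outside $F_\iota$.

\begin{proposition}\label{prop:aut}
The numbers $\pi_n$ satisfy \eqref{eq:rec}.
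\end{proposition}

\begin{proof}
We follow the $a_{n+1}^\iota$-diffusion through the tree, using the strong Markov property at each step.

\emph{Step 1: from track to track.} At a point of $\Gamma$, condition \eqref{eq:tube} holds for the root with $\mathbf n=-v_*$. Suppose that the particle leaves the tube of a track through an end at a junction of type (3). Its transverse position is within $\rho=\theta/4$ of $C$. By \eqref{eq:cross} it is on the flat side of the next track, and the inner half of the new tube $\mathcal N_{2\rho}$ lies in that track. The outer half meets only tracks of the parent segment, whose direction is $\pm\mathbf n$. So \eqref{eq:tube} holds again, and Lemma \ref{lem:track} applies.

\emph{Step 2: entering a site.} At the end of an entry, the particle has $\xi\cdot v_*=r+h$ in local coordinates, and is within $\zeta$ of $\R v_*$. Consider the cylinder
\[
\{r<\xi\cdot v_*<2r,\ \dist(\xi,\R v_*)<r/2\}.
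\]
In it the coefficient is at most $I$ and fixes $v_*$. So, in rescaled time, $\xi\cdot v_*$ is a Brownian motion, and the mean exit time is at most $hr$. The particle leaves through the top with probability at most $h/r$. By Chebyshev's inequality it leaves through the side with probability at most $16dh/r$. It therefore reaches the bottom, which is $\Gamma$, except with probability $\eta$.

\emph{Step 3: the call.} From then on, the process in local coordinates is the $a_n^\iota$-diffusion, until it leaves $Q$ or comes within $2\zeta$ of $E$. By Lemma \ref{lem:polar}, the second alternative has probability at most $\eta$. Say that the call is \emph{wrong} if the first alternative occurs and the exit point is not in $F_\iota$. Given the past, this has probability at most $\pi_n$.

\emph{Step 4: leaving a site.} Whether or not the call is wrong, the exit point in the first alternative has $|\xi_i|=1$ for some $i$, and $|\xi_j|\le1-2\zeta$ for $j\ne i$. It lies on a wall of type $i$, and the inner half of its tube $\mathcal N_{2\rho}$ lies in that wall. On the outer half,
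\[
1-\zeta/4\le|\xi_i|<1,\qquad|\xi_j|\le1-\zeta\quad\text{for }j\ne i,i+1 .
\]
The only other walls that could meet this region have type $k$ with $|\xi_k|\ge1$, hence $k=i+1$. But on those walls $|\xi_i|\le1-\zeta$. The entry is missed too, because $|\xi_i|-|\xi_{i+2}|>\zeta/2$. Inside $Q$, the only tracks of $a_n^\iota$ that come this close to the face are chords with direction $e_i$, on which the coefficient fixes $e_i$. So \eqref{eq:tube} holds with $\mathbf n=\pm e_i$, and the particle takes the outlet with direction $e_{i+1}$.

\emph{Step 5: the majority.} A route through the tree uses $3d+10$ tracks and three sites. The exceptional events in Lemma \ref{lem:track}, in Step 2 and in Lemma \ref{lem:polar} have total probability at most $9\eta=\delta/2$. At least two calls are wrong with probability at most $3\pi_n^2$.

Outside these events, at least two of the outlets taken have direction $e_{\iota+2}$. The particle then passes through an endpoint with label $\iota$, and leaves $Q$ along a chord, through $F_\iota$. This proves the recursion. For $a_0^\iota$ only Step 1 is needed, and it gives $\pi_0\le\delta$.
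\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:non}(b)]
Fix $x\in\Gamma$, and let $\bP^\iota$ be a limit point of the $a_n^\iota$-diffusions started from $x$. By Lemma \ref{lem:sub}, both laws solve the martingale problem for $a$, and $\sigma=a^{1/2}$ has the stated regularity.

Under $\bP^\iota$ each coordinate is a Brownian motion run at a speed between $\kappa$ and $1$. So the path reaches $\partial Q$, and immediately afterwards visits the complement of $\overline Q$. The exit point is therefore a $\bP^\iota$-almost surely continuous functional. By Proposition \ref{prop:aut}, it lies in the closed set $F_\iota$ with probability at least $1-\delta$. Since $F_0\cap F_1=\emptyset$, we have $\bP^0\ne\bP^1$.
\end{proof}

\section{The martingale problem for Young SDEs}\label{sec:young}
\subsection{The sharp threshold}
We first recall the positive result that we use. An elliptic $a$ belongs to $\mathrm{VMO}_x$ if
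\[
\omega(r)=\sup_{t,x}\frac1{r^2|B_r|^2}\int_t^{t+r^2}\!\!\iint_{B_r(x)^2}|a(u,y)-a(u,z)|\,dy\,dz\,du
\]
tends to zero with $r$. For such $a$, Krylov \cite{K07} proved that the problem
\[
\partial_tv+\tfrac12a:D^2v=-f,\qquad v(T,\cdot)=0
\]
has a solution $v\in W^{1,2}_m((0,T)\times\R^d)$ for every $m\in(1,\infty)$ and $f\in L^m$.

Take $m=d+1$. The It\^o--Krylov formula \cite[Chapter 2]{K80} gives $\E\int_t^Tf(u,X_u)\,du=v(t,x)$ for every solution of the martingale problem started from $(t,x)$. This determines the one-dimensional marginals, and uniqueness follows by \cite[Section 6.2]{SV}. Existence holds for every elliptic coefficient \cite[Chapter 2]{K80}.

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
\emph{Step 1: the case $b=g=0$.} Necessity in (a) and (b) follows from Theorem \ref{thm:non} with $\delta$ small. For sufficiency in (a), extend $\sigma$ by $I$ to all times. The Poincar\'e and H\"older inequalities give
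\[
\omega(r)\le Cr^{s-d/p-2/q}\sup_t\big\|[\sigma]_{s,p}\big\|_{L^q(t,t+r^2)} .
\]
This tends to zero if $d/p+2/q<s$, and also if $d/p+2/q=s$ and $q<\infty$. In (b), the same inequality holds without the time integration, and with the seminorm taken over $B_r(x)$. When $sp=d$, this local seminorm tends to zero uniformly in $x$, by absolute continuity of the integral.

\emph{Step 2: the general case of (a).} Let $\phi_t$ be the flow of the Young equation $d\phi=g(\phi)\,d\gamma$, and let $\psi_t=\phi_t^{-1}$. These maps are the identity outside a compact set and have bounded derivatives of all positive orders. Moreover,
\[
\psi_t-\psi_u=-(D\psi_u)g\,(\gamma_t-\gamma_u)+O(|t-u|^{2\beta}).
\]
Let $X$ solve \eqref{eq:SDE} and put $M=\int b\,dt+\int\sigma\,dW$. Fix $\vartheta\in(\frac13,\frac12)$ with $\beta+\vartheta>1$. Then
\[
X_t-X_u=g(X_u)(\gamma_t-\gamma_u)+M_t-M_u+O(|t-u|^{\beta+\vartheta}).
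\]
For $Y_t=\psi_t(X_t)$ the terms linear in $\gamma_t-\gamma_u$ cancel, and Taylor's formula gives
\[
Y_t-Y_u=D\psi_u(X_u)(M_t-M_u)+\tfrac12D^2\psi_u(X_u)[M_t-M_u]^{\otimes2}+o(|t-u|).
\]
Summing over partitions, we find that $Y$ solves an It\^o equation with a bounded drift and with diffusion coefficient
\[
\tilde\sigma(t,\cdot)=\big(D\psi_t\,\sigma(t,\cdot)\big)\circ\phi_t .
\]
The same expansion for $\phi_t(Y_t)$ gives the converse. By Girsanov's theorem, the bounded drift affects neither existence nor uniqueness in law.

Finally, $\sigma\mapsto\tilde\sigma$ is a bijection of $\mathcal E^q_{s,p}$. Indeed, this map and its inverse consist of a composition with uniformly bi-Lipschitz maps and a multiplication by smooth, uniformly invertible matrices equal to $I$ outside a fixed compact set. The claim now follows from Step 1.
\end{proof}

\subsection{The Krylov--Young property}
Let $m\in(d,\infty)$ and $\beta_0\in(\frac12,1)$, and put $\mathbb S=L^\infty_tB^1_{m,\infty}\cap C^{1/2}_tB^0_{m,\infty}$. Following \cite[Definition 4.3]{BCLL}, a law has the \emph{Krylov--Young property} if there are $C$ and $\vartheta>\frac12$ such that
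\begin{multline}\label{eq:KY}
\E\Big(\int_{t_0}^{t_1}|f(t,X_t)|\,dt+\Big|\int_{t_0}^{t_1}\varrho(t,X_t)\,d\Upsilon_t\Big|\ \Big|\ \mathcal F_{t_0}\Big)\\
\le C(t_1-t_0)^\vartheta\big(\|f\|_{L^\infty_tL^m_x}+\|\Upsilon\|_{C^{\beta_0}}\|\varrho\|_{\mathbb S}\big)
\end{multline}
for all $0\le t_0<t_1\le1$, all $f$ and $\varrho$, and all smooth paths $\Upsilon$.

\begin{proposition}\label{prop:KY}
Let $a$ be the coefficient constructed for Theorem \ref{thm:non}(a), with $\delta<1-d/m$. Then every solution of its martingale problem has the Krylov--Young property.
\end{proposition}

\begin{proof}
\emph{Step 1: the Lebesgue integral.} Let $J$ be the projection of the singular set $K$ onto the time axis, and put $D(t)=\dist(t,J)$. The set $\{D\le\eps^{2n}\}$ has measure at most $CN^n\eps^{2n}\le C\eps^{(2-\delta)n}$. Hence $\int_0^1D^{\delta-1}\,dt<\infty$. A term with $|\omega|=n$ in \eqref{eq:an} is supported in $\{D\le C\eps^{2n}\}$, so
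\[
|\nabla a|^2+|\partial_ta|\le C/D(t).
\]
Let $t>t_0$ with $t\notin J$, and put $h=\frac12\min\{t-t_0,D(t)\}$. On $[t-h,t]$ we have $|\nabla a|^2+|\partial_ta|\le C/h$. By scaling and the classical bound for fundamental solutions with H\"older coefficients \cite[Chapter 1]{Fr}, the law of $X_t$ given $\mathcal F_{t-h}$ has a density bounded by $Ch^{-d/2}$. Therefore
\[
\E\big(|f(t,X_t)|\mid\mathcal F_{t_0}\big)\le C\big((t-t_0)^{-\frac d{2m}}+D(t)^{-\frac d{2m}}\big)\|f(t)\|_{L^m}.
\]
Integrating and using H\"older's inequality, we obtain the first half of \eqref{eq:KY} with exponent $\vartheta_0=1-\frac d{2m(1-\delta)}>\frac12$.

\emph{Step 2: the Young integral.} We use a blockwise form of the semigroup estimate in \cite[Section 2]{BCLL}. Normalize $\|\varrho\|_{\mathbb S}=\|\Upsilon\|_{C^{\beta_0}}=1$, and put $\ell=t_1-t_0$. With $P$ the heat semigroup, define
\[
R_t=\int_t^{t_1}P_{u-t}\varrho_u\,d\Upsilon_u,\qquad t\in[t_0,t_1].
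\]
Let $\Delta_j$ be the Littlewood--Paley blocks. We use Bernstein's inequality and the bound $\|P_u\Delta_jf\|_{L^m}\le Ce^{-c4^ju}\|\Delta_jf\|_{L^m}$ for $u\le1$ \cite[Chapter 2]{BCD}.

Cut $[t,t_1]$ into consecutive intervals of length $h_j=\min\{\ell,4^{-j}\}$, the last one possibly shorter. On the $k$th interval, the $L^m$-valued function $u\mapsto P_{u-t}\Delta_j\varrho_u$ is bounded by $Ce^{-ck}2^{-j}$ and has $\frac12$-H\"older constant at most $Ce^{-ck}$. Young's inequality and summation over $k$ give
\[
\|\Delta_jR_t\|_{L^m}\le C\big(2^{-j}h_j^{\beta_0}+h_j^{\beta_0+\frac12}\big)\le C2^{-j}h_j^{\beta_0}.
\]
Since $m>d$ and $2\beta_0>1$, summation over $j$ yields
\begin{equation}\label{eq:R}
\|R_t\|_{L^\infty}\le C\ell^{\beta_0},\qquad\|\nabla R_t\|_{L^\infty}+\|D^2R_t\|_{L^m}\le C\ell^{\beta_0-\frac12}.
\end{equation}

Suppose first that $\varrho$ has only finitely many nonzero blocks. Since $\partial_tR+\frac12\Delta R=-\varrho\,\dot\Upsilon$, It\^o's formula gives
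\begin{multline*}
\int_{t_0}^{t_1}\varrho(t,X_t)\,d\Upsilon_t=R_{t_0}(X_{t_0})+\frac12\int_{t_0}^{t_1}\big((a-I):D^2R\big)(t,X_t)\,dt\\
+\int_{t_0}^{t_1}\nabla R_t(X_t)\cdot dX_t .
\end{multline*}
By \eqref{eq:R}, Step 1 and It\^o's isometry, the absolute value of each term on the right has conditional expectation at most $C\ell^{\beta_0}$. For general $\varrho$, the Littlewood--Paley partial sums are bounded in $\mathbb S$ and converge to $\varrho$ uniformly, so the bound persists. This proves \eqref{eq:KY} with $\vartheta=\min\{\vartheta_0,\beta_0\}$.
\end{proof}

\end{document}
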